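\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\RG}{R\Gamma}
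\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\fppf}{\mathrm{fppf}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[A Barth theorem in positive characteristic]
{Fibered powers of tangent bundles, Kodaira vanishing, and a crystalline Barth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Barth type theorem for the cohomology theories which detect $p$-torsion in characteristic $p$. Let $X\subset\PP^N$ be a smooth closed subvariety of dimension $n$ and codimension $c$. We show that $X$ has the same Hodge, de Rham and integral crystalline cohomology as $\PP^N$ in all degrees less than $n/c$. No assumption is made on $p$, on the degree or the equations of $X$, or on the existence of a lifting. The proof rests on a vanishing theorem: $\rH^i(X,\Omega^j_X\otimes L^{-1})=0$ for every ample line bundle $L$ whenever $(i+j)c<n$. This also holds for smooth subvarieties of abelian varieties and of products of projective spaces. As applications, we obtain a Barth theorem for flat cohomology, and we show that the Brauer group of $X$ vanishes when $n>2c$, which is the range of Hartshorne's conjecture on complete intersections.
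\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our purpose is to extend Barth's theorem on varieties of small codimension to Hodge, de Rham and integral crystalline cohomology in positive characteristic. We deduce the extension from a vanishing theorem of Kodaira type, which we prove by working on all the fibered powers of the affine tangent bundle at once. There are further consequences for flat cohomology, Brauer groups and singular varieties. The following subsections state these results and compare them with earlier work.

Unless we say otherwise, $k$ is an algebraically closed field of characteristic $p>0$, and varieties over $k$ are irreducible and reduced. We write $W$ for the ring of Witt vectors of $k$.

\subsection{Barth's theorem in positive characteristic}

Let $X\subset\PP^N$ be a smooth closed subvariety of dimension $n\geq1$ and codimension $c\geq1$. Over the complex numbers, Barth \cite{Barth} showed that $X$ has the rational cohomology of $\PP^N$ in degrees at most $n-c$, and Larsen \cite{Larsen} proved this with integer coefficients. By the Hodge decomposition, the same holds for the groups $\rH^i(X,\Omega^j_X)$ with $i+j\leq n-c$.

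In characteristic $p$, the analogous statement is known for \'etale cohomology with coefficients prime to $p$ (see Lyubeznik \cite{Lyubeznik} and Arkhipov--Bondarko \cite{AB}). For coherent cohomology, Hartshorne and Speiser \cite{HS} showed that Frobenius acts nilpotently on $\rH^i(X,\cO_X)$ for $0<i\leq n-c$. These results leave open whether $\rH^i(X,\cO_X)$ actually vanishes, and whether the crystalline cohomology of $X$ can have torsion in low degrees. The basic problem is the following:
\begin{quote}
Fix a degree $s$ and a codimension $c$. If $n$ is large enough, does every smooth $X\subset\PP^{n+c}$ have the Hodge, de Rham and crystalline cohomology of projective space in degree $s$?
\end{quote}
Our first theorem says that it does, and that $n>sc$ is large enough.

\begin{theorem*}[cf. Theorems~\ref{thm:hodge} and \ref{thm:cris}]
Let $X\subset\PP^N$ be a smooth closed subvariety of dimension $n$ and codimension $c$, and put $m=\lceil n/c\rceil$. The restriction maps
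\begin{gather*}
\rH^i(\PP^N,\Omega^j_{\PP^N})\to\rH^i(X,\Omega^j_X)\qquad(i+j=s),\\
\rH^s_{\dR}(\PP^N)\to\rH^s_{\dR}(X),\qquad
\rH^s_{\cris}(\PP^N/W)\to\rH^s_{\cris}(X/W)
\end{gather*}
are bijective for $s<m$ and injective for $s=m$. The groups $\rH^s_{\cris}(X/W)$ are torsion-free for $s\leq m$.
\end{theorem*}

For complete intersections this is known in all degrees $s<n$, by Deligne \cite{Deligne} in the smooth case and by Antieau, Bhatt and Mathew \cite[\S5]{ABM} in general. It is therefore also known when the degree of $X$ is so small that $X$ must be a complete intersection; see Fedorov \cite{Fedorov} for a recent result of this kind in all characteristics. For arbitrary smooth $X$, we know of no earlier answer in any degree $s\geq2$ and any codimension $c\geq2$, however large $n$ may be. Hartshorne's conjecture \cite{Hartshorne}, that $X$ is a complete intersection when $n>2c$, predicts our conclusions in these degrees. The theorem proves them unconditionally.

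\begin{remark}
We do not obtain Barth's full range. The conditions $s<n/c$ and $s\leq n-c$ agree when $c=1$ or $n=c+1$, but ours is more restrictive when $c\geq2$ and $n\geq c+2$. We do not know whether the theorem remains true for $n/c\leq s\leq n-c$.
\end{remark}

\subsection{Kodaira--Akizuki--Nakano vanishing}

Over $\mathbb C$, the coherent form of Barth's theorem can be derived from vanishing theorems, as was done by Schneider and Zintl \cite{SZ}. In characteristic $p$ these are not available, since Kodaira vanishing fails \cite{Raynaud}. We prove that small codimension restores it in low degrees.

\begin{theorem*}[cf. Corollary~\ref{cor:KAN}]
Let $P$ be a product of an abelian variety, possibly zero, and finitely many projective spaces. Let $X\subset P$ be a smooth closed subvariety of dimension $n$ and codimension $c\geq1$. For every ample line bundle $L$ on $X$,
\[
\rH^i(X,\Omega^j_X\otimes L^{-1})=0\qquad\text{if }(i+j)c<n.
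\]
\end{theorem*}

Here $L$ need not come from $P$, and the normal bundle need not be ample. For $c=1$ we get the full Kodaira--Akizuki--Nakano theorem on every smooth divisor in $P$.

The known general vanishing theorems in characteristic $p$ have hypotheses of a different kind. Deligne and Illusie \cite{DI} assume that $X$ lifts to $W/p^2$, and obtain vanishing for $i+j<\min(n,p)$. Petrov \cite{Petrov} and Ishizuka--Yoshikawa \cite{IY} assume a splitting condition, such as quasi-$F$-splitting. Cotner and Zavyalov \cite[\S2]{CZ} treat local complete intersections with nef normal bundle, but only for sufficiently high powers of $L$.

Here is the idea of the proof for $X\subset\PP^N$. By Serre vanishing, it is enough to prove that Frobenius is injective on $\rH^i(X,L^{-s})$ for all $s\geq1$. The Cartier operator reduces this to the vanishing of cohomology groups of lower degree, with coefficients in differential forms. The argument cannot simply be repeated for these groups, because we have no control of the Frobenius pullbacks of $\Omega^1_X$. We therefore introduce the varieties
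\[
T_t=\{(x,v_1,\dots,v_t) : x\in X,\ v_1,\dots,v_t\in\widehat T_xX\},
\]
where $\widehat T_xX\subset k^{N+1}$ is the affine tangent space. Differential $a$-forms on $T_t$ can be resolved by \emph{functions} on $T_{t+a}$, and Frobenius preserves functions. This gives an induction in which each new factor lowers the cohomological degree by one and costs $c$ in the range of Serre vanishing.

A similar trade between the number of factors and the cohomological degree is used by Basu and Patel \cite[\S6.2]{BP}, with iterated relative joins, to compute $\ell$-adic Betti numbers of images of projections. Ranges of the form $n/c$ also occur in Faltings' bound for local cohomological dimension \cite{Faltings}.

\subsection{Flat cohomology and Brauer groups}

Cotner and Zavyalov \cite{CZ} proved a Lefschetz theorem for the flat cohomology of complete intersections, by reducing it to a statement on Hodge cohomology. Their reduction now applies to all smooth subvarieties.

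\begin{theorem*}[cf. Theorem~\ref{thm:flat} and Corollary~\ref{cor:brauer}]
Let $X\subset\PP^N$ be a smooth closed subvariety of dimension $n$ and codimension $c$, and let $G$ be a finite commutative group scheme over $k$. Then $\rH^s_{\fppf}(\PP^N,G)\to\rH^s_{\fppf}(X,G)$ is bijective for $s<n/c$. If $n>2c$, then $\Br(X)=0$.
\end{theorem*}

The new part of the last assertion is the vanishing of the $p$-primary torsion.

Section~\ref{sec:vanishing} contains the proof of the vanishing theorem. In Section~\ref{sec:barth} we deduce the Barth theorem, first over $k$ and then over a general base. Section~\ref{sec:flat} treats flat cohomology and the Brauer group, and Section~\ref{sec:singular} treats Cohen--Macaulay varieties with a small singular locus.

\section{Vanishing on fibered powers of the tangent bundle}\label{sec:vanishing}

Throughout this section, $X$ is a smooth projective variety of dimension $n$ over $k$. The letter $F$ always denotes an absolute Frobenius morphism.

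\subsection{Presentations of the cotangent bundle}

The embedding of $X$ enters only through the following structure.

\begin{definition}\label{def:presentation}
Let $c\geq1$. A \emph{$c$-presentation} of $X$ is a pair of exact sequences of vector bundles
\begin{gather}
0\to R\to A\to E\to0,\label{eqn:RAE}\\
0\to\Omega^1_X\to E\otimes D^{-1}\to\cO_X^{\oplus r}\to0,\label{eqn:euler}
\end{gather}
where $R$ has rank at most $c$, the bundle $A$ is a direct sum of inverses of nef line bundles, $D$ is a nef line bundle, and $r\geq0$.
\end{definition}

\begin{example}\label{eg:PN}
Let $X\subset\PP^N$ have codimension $c$ and normal bundle $\cN$. The Euler sequence
\[
0\to\Omega^1_{\PP^N}\to\cO(-1)^{\oplus(N+1)}\to\cO\to0
\]
makes $\cN^\vee(1)$ a subbundle of $\cO_X^{\oplus(N+1)}$. Put
\[
R=\cN^\vee(1),\qquad A=\cO_X^{\oplus(N+1)},\qquad E=A/R.
\]
Restricting the Euler sequence to $X$ and dividing by $\cN^\vee$ gives \eqref{eqn:euler} with $D=\cO_X(1)$ and $r=1$. The fiber of $E^\vee$ at $x$ is the affine tangent space $\widehat T_xX$.
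\end{example}

\begin{example}\label{eg:product}
Let $P=B\times\PP^{N_1}\times\dots\times\PP^{N_r}$, with $B$ an abelian variety. The bundle $\Omega^1_B$ is trivial. So the Euler sequences of the factors give an exact sequence
\[
0\to\Omega^1_P\to A_P\to\cO_P^{\oplus r}\to0,
\]
in which $A_P$ is a direct sum of inverses of nef line bundles. If $X\subset P$ has codimension $c$ and normal bundle $\cN$, we obtain a $c$-presentation with $R=\cN^\vee$, $A=A_P|_X$, $E=A/R$ and $D=\cO_X$.
\end{example}

\subsection{Fibered powers and levels}

Fix a $c$-presentation of $X$. For $t\geq0$, put
\[
\cS_t=\Sym(E^{\oplus t})=\bigoplus_{a_1,\dots,a_t\geq0}\Sym^{a_1}E\otimes\dots\otimes\Sym^{a_t}E,
\]
and let $\pi\colon T_t=\Spec_X\cS_t\to X$. Thus $T_t$ is the $t$-fold fibered power over $X$ of the total space of $E^\vee$. It is smooth, and $T_0=X$. Since $\pi$ is affine,
\[
\rH^i(T_t,\pi^*G)=\rH^i(X,\cS_t\otimes G)
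\]
for any vector bundle $G$ on $X$. We use freely that cohomology on $X$ commutes with direct sums.

\begin{definition}\label{def:level}
Let $\cC_t$ be the smallest class of vector bundles on $X$, closed under isomorphism, with the following two properties.
\begin{enumerate}[(i)]
\item It contains $\Sym^{a_1}E\otimes\dots\otimes\Sym^{a_t}E\otimes M^{-1}$ for all $a_1,\dots,a_t\geq0$ and all nef line bundles $M$.
\item If $0\to G'\to G\to G''\to0$ is an exact sequence of vector bundles with $G''\in\cC_t$, then $G'\in\cC_t$ if and only if $G\in\cC_t$.
\end{enumerate}
We say that the members of $\cC_t$ have \emph{level $t$}.
\end{definition}

Property (ii) says that $\cC_t$ is closed under extensions and under kernels of surjections. We do not ask for it to be closed under cokernels.

\begin{lemma}\label{lem:level}
\leavevmode
\begin{enumerate}[(a)]
\item We have $\cC_t\subset\cC_{t+1}$. If $G\in\cC_s$ and $G'\in\cC_t$, then $G\otimes G'\in\cC_{s+t}$.
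\item The bundles $\wedge^aE$ and $\Omega^a_X$ have level $a$.
\item Suppose that $\rH^h(X,\cS_t\otimes L^{-1})=0$ for all $h\leq i$ and all ample $L$. Then $\rH^h(X,G\otimes L^{-1})=0$ for all $h\leq i$, all ample $L$ and all $G\in\cC_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For the inclusion, take $a_{t+1}=0$ in (i). The assertion on tensor products is clear if $G$ and $G'$ are both of the form (i). Tensoring with a vector bundle is exact, so the assertion extends by (ii), first to all $G'$ and then to all $G$.

(b) We use induction on $a$, the case $a=0$ being clear. For $a\geq1$, the Koszul complex
\[
0\to\wedge^aE\to\wedge^{a-1}E\otimes\Sym^1E\to\dots\to\wedge^1E\otimes\Sym^{a-1}E\to\Sym^aE\to0
\]
is exact in every characteristic. For $b\geq1$, the term $\wedge^{a-b}E\otimes\Sym^bE$ lies in $\cC_{a-b+1}\subset\cC_a$, by induction and (a). Taking successive kernels, starting from the right, gives $\wedge^aE\in\cC_a$.

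It follows from (a) that $\wedge^a(E\otimes D^{-1})=\wedge^aE\otimes D^{-a}$ lies in $\cC_a$. By \eqref{eqn:euler}, this bundle contains $\Omega^a_X$ as a subbundle. The quotient has a filtration with graded pieces $\Omega_X^{a-b}\otimes\wedge^b(\cO_X^{\oplus r})$, for $1\leq b\leq a$, so it lies in $\cC_a$ by induction. Hence $\Omega^a_X\in\cC_a$ by (ii).

(c) A bundle of the form (i) is a direct summand of $\cS_t\otimes M^{-1}$, and $L\otimes M$ is ample. So the conclusion holds for such bundles. By the long exact cohomology sequence, the class of bundles for which the conclusion holds has property (ii).
\end{proof}

\subsection{Proof of the vanishing theorem}

We can now state the main result of this section.

\begin{theorem}\label{thm:vanishing}
Suppose that $X$ has a $c$-presentation. Let $G$ be a vector bundle of level $j$, and let $L$ be an ample line bundle. Then
\[
\rH^i(X,G\otimes L^{-1})=0\qquad\text{if }(i+j)c<n.
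\]
\end{theorem}

\begin{corollary}\label{cor:KAN}
Let $X$ be a smooth closed subvariety of dimension $n$ and codimension $c\geq1$ in a product of an abelian variety and projective spaces. If $L$ is ample on $X$ and $(i+j)c<n$, then
\[
\rH^i(X,\Omega^j_X\otimes L^{-1})=0\qquad\text{and}\qquad
\rH^i(X,(\Omega^1_X)^{\otimes j}\otimes L^{-1})=0.
\]
\end{corollary}

\begin{proof}
Use the presentation of Example~\ref{eg:product}. The bundles $\Omega^j_X$ and $(\Omega^1_X)^{\otimes j}$ have level $j$ by Lemma~\ref{lem:level}(a) and (b).
\end{proof}

By Lemma~\ref{lem:level}(c), Theorem~\ref{thm:vanishing} follows from the next statement about line bundles on the fibered powers.

\begin{proposition}\label{prop:powers}
If $L$ is an ample line bundle on $X$ and $(i+t)c<n$, then $\rH^i(T_t,\pi^*L^{-1})=0$.
\end{proposition}

The proof needs two lemmas. The first gives the vanishing for high powers of $L$. It uses Fujita's vanishing theorem (\cite{Fujita}; see also \cite[Theorem 1.5]{Keeler}), which holds in all characteristics and reads as follows. Given a coherent sheaf $\mathcal G$ and an ample line bundle $L$ on $X$, there is a $q_0$ such that $\rH^h(X,\mathcal G\otimes L^q\otimes M)=0$ for all $h>0$, all $q\geq q_0$ and all nef line bundles $M$.

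\begin{lemma}\label{lem:asymptotic}
Fix $t\geq0$ and an ample line bundle $L$. For all sufficiently large $q$,
\[
\rH^i(T_t,\pi^*L^{-q})=0\qquad\text{if }i+tc<n.
\]
\end{lemma}

\begin{proof}
By \eqref{eqn:RAE}, the algebra $\cS_t$ is the quotient of $\Sym(A^{\oplus t})$ by the ideal generated by $R^{\oplus t}$. Locally this ideal is generated by at most $tc$ of the variables of a polynomial ring. So $\cS_t$ has a left Koszul resolution with terms
\[
\wedge^b(R^{\oplus t})\otimes\Sym(A^{\oplus t}),\qquad0\leq b\leq tc.
\]
The sheaf $\Sym(A^{\oplus t})$ is a direct sum of line bundles $M^{-1}$ with $M$ nef. By Serre duality, $\rH^h(X,\wedge^b(R^{\oplus t})\otimes M^{-1}\otimes L^{-q})$ is dual to
\[
\rH^{n-h}\bigl(X,\omega_X\otimes\wedge^b(R^{\oplus t})^\vee\otimes M\otimes L^q\bigr).
\]
By Fujita's theorem, there is one $q_0$ such that these groups vanish for all $q\geq q_0$, all $h<n$, all $b$ and all nef $M$. Only the groups with $h=i+b$ contribute to $\rH^i(X,\cS_t\otimes L^{-q})$, and $i+b\leq i+tc<n$.
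\end{proof}

The second lemma is the standard way of proving injectivity of Frobenius with the Cartier operator. In degree one it is the method of Tango \cite{Tango}, and in higher degrees it is used for instance by Hara \cite{Hara}. We state it abstractly, since we need it for two different complexes.

\begin{lemma}\label{lem:cartier}
Let $\cA^\bullet$ be a complex of abelian sheaves on a space $Y$, concentrated in degrees $\geq0$, with cohomology sheaves $\cH^a$. Let $i\geq0$, and suppose that
\[
\rH^h(Y,\cA^a)=\rH^h(Y,\cH^a)=0\qquad\text{whenever }a\geq1\text{ and }h+a\leq i.
\]
Then $\rH^i(Y,\cH^0)\to\rH^i(Y,\cA^0)$ is injective.
\end{lemma}

\begin{proof}
Let $B^a\subset Z^a\subset\cA^a$ be the sheaves of boundaries and cycles. We show by descending induction that $\rH^{i-a}(B^a)=0$ for all $a\geq1$. This is trivial for $a>i$. The sequences $0\to Z^a\to\cA^a\to B^{a+1}\to0$ and $0\to B^a\to Z^a\to\cH^a\to0$ give exact sequences
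\begin{gather*}
\rH^{i-a-1}(B^{a+1})\to\rH^{i-a}(Z^a)\to\rH^{i-a}(\cA^a),\\
\rH^{i-a-1}(\cH^a)\to\rH^{i-a}(B^a)\to\rH^{i-a}(Z^a).
\end{gather*}
The first shows that $\rH^{i-a}(Z^a)=0$, and then the second shows that $\rH^{i-a}(B^a)=0$. In particular $\rH^{i-1}(B^1)=0$. The lemma now follows from the sequence $0\to\cH^0\to\cA^0\to B^1\to0$.
\end{proof}

Recall that for a smooth $k$-scheme $Y$, the complex $F_*\Omega^\bullet_Y$ is $\cO_Y$-linear. The inverse Cartier operator is an isomorphism
\begin{equation}\label{eqn:cartier}
C^{-1}\colon\Omega^a_Y\xrightarrow{\ \sim\ }\cH^a(F_*\Omega^\bullet_Y),
\end{equation}
which is multiplicative and satisfies $C^{-1}(f)=f^p$ and $C^{-1}(df)=f^{p-1}df$ \cite[Theorem 7.2]{Katz}.

\begin{proof}[Proof of Proposition~\ref{prop:powers}]
We argue by induction on $i$, proving the statement for all $t$ and all $L$ together. Suppose that $(i+t)c<n$, and that the proposition holds in all degrees less than $i$. (For $i=0$ this assumption is empty.)

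\smallskip
\emph{Step 1. For every ample $L$ we have}
\begin{equation}\label{eqn:forms}
\rH^h(T_t,\Omega^a_{T_t}\otimes\pi^*L^{-1})=0\qquad\text{if }a\geq1\text{ and }h+a\leq i.
\end{equation}
The exact sequence
\[
0\to\pi^*\Omega^1_X\to\Omega^1_{T_t}\to\pi^*E^{\oplus t}\to0
\]
gives $\Omega^a_{T_t}$ a finite filtration whose graded pieces are direct sums of bundles $\pi^*G$, where
\[
G=\Omega_X^{a_0}\otimes\wedge^{a_1}E\otimes\dots\otimes\wedge^{a_t}E,\qquad a_0+\dots+a_t=a.
\]
By Lemma~\ref{lem:level}(a) and (b), $G$ has level $a$, and $\cS_t\otimes G$ is a direct sum of bundles of level $t+a$.

For $0\leq h\leq i-a$ we have $h<i$ and
\[
(h+t+a)c\leq(i+t)c<n.
\]
So the inductive hypothesis, applied to $T_{t+a}$, gives $\rH^h(X,\cS_{t+a}\otimes L^{-1})=0$ for all such $h$ and all ample $L$. By Lemma~\ref{lem:level}(c),
\[
\rH^h(T_t,\pi^*(G\otimes L^{-1}))=\rH^h(X,\cS_t\otimes G\otimes L^{-1})=0.
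\]
This proves \eqref{eqn:forms}.

\smallskip
\emph{Step 2. For every ample $L$ there is an injection}
\[
\rH^i(T_t,\pi^*L^{-1})\hookrightarrow\rH^i(T_t,\pi^*L^{-p}).
\]
Consider the complex $\cA^\bullet=F_*\Omega^\bullet_{T_t}\otimes\pi^*L^{-1}$. By the projection formula and \eqref{eqn:cartier},
\[
\cA^a\cong F_*(\Omega^a_{T_t}\otimes\pi^*L^{-p}),\qquad
\cH^a\cong\Omega^a_{T_t}\otimes\pi^*L^{-1}.
\]
Step 1, applied to $L^p$ and to $L$, gives the hypothesis of Lemma~\ref{lem:cartier}. The conclusion of that lemma is the required injection.

\smallskip
\emph{Step 3.} Applying Step 2 to $L,L^p,L^{p^2},\dots$, we embed $\rH^i(T_t,\pi^*L^{-1})$ in $\rH^i(T_t,\pi^*L^{-p^e})$ for every $e\geq0$. Since $i+tc\leq(i+t)c<n$, the latter group vanishes for large $e$ by Lemma~\ref{lem:asymptotic}.
\end{proof}

\begin{example}
It may help to follow the induction for $\rH^2(X,L^{-1})$. Write $L'$ for a varying ample line bundle. Injectivity of Frobenius on $X$ requires the vanishing of
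\[
\rH^1(X,\Omega^1_X\otimes L'^{-1}),\qquad\rH^0(X,\Omega^1_X\otimes L'^{-1}),\qquad\rH^0(X,\Omega^2_X\otimes L'^{-1}).
\]
These are controlled by $\rH^1$ on $T_1$ and by $\rH^0$ on $T_1$ and $T_2$. Injectivity of Frobenius on $\rH^1(T_1,\pi^*L'^{-1})$ leads again to $\rH^0$ on $T_2$. So Lemma~\ref{lem:asymptotic} is used with $(i,t)=(2,0)$, $(1,1)$, $(0,1)$ and $(0,2)$. The last case requires $n>2c$.
\end{example}

\section{Hodge, de Rham and crystalline cohomology}\label{sec:barth}

In this section and the next, $X\subset\PP^N$ is a smooth closed subvariety of dimension $n\geq1$ and codimension $c\geq1$. We use the presentation of Example~\ref{eg:PN}.

\begin{notation}
Put $m=\lceil n/c\rceil$, so that an integer $s$ satisfies $s<m$ if and only if $sc<n$. If $1\leq s<m$, then $n\geq sc+1\geq s+c$. Hence
\begin{equation}\label{eqn:range}
1\leq s<m\quad\Longrightarrow\quad s\leq n-c.
\end{equation}
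We say that a complex lies in $D^{\geq d}$ if its cohomology vanishes in degrees less than $d$. The cone of a map lies in $D^{\geq d}$ exactly when the map is bijective on cohomology in degrees less than $d$ and injective in degree $d$. Finally, put
\[
C_j=\cone\bigl(\RG(\PP^N,\Omega^j_{\PP^N})\to\RG(X,\Omega^j_X)\bigr),\qquad E_j=\wedge^j(E(-1)).
\]
\end{notation}

\subsection{Hodge cohomology}

\begin{theorem}\label{thm:hodge}
For every $j\geq0$, the complex $C_j$ lies in $D^{\geq m-j}$. In other words, $\rH^i(\PP^N,\Omega^j_{\PP^N})\to\rH^i(X,\Omega^j_X)$ is bijective for $i+j<m$ and injective for $i+j=m$.
\end{theorem}

In the terminology of \cite[Definition 5.1]{ABM}, the inclusion $X\hookrightarrow\PP^N$ is a \emph{Hodge $m$-equivalence}.

We have $E_j=\wedge^jE\otimes\cO_X(-j)$. The bundle $\wedge^jE$ has level $j$, and $\cO_X(j)$ is ample for $j\geq1$. So Theorem~\ref{thm:vanishing} gives
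\begin{equation}\label{eqn:Ej}
\rH^i(X,E_j)=0\qquad\text{if }j\geq1\text{ and }i+j<m.
\end{equation}
The case $j=0$ is handled by the next two lemmas.

\begin{lemma}\label{lem:injective}
Frobenius is injective on $\rH^i(X,\cO_X)$ for $i<m$.
\end{lemma}

\begin{lemma}[Hartshorne--Speiser \cite{HS}]\label{lem:nilpotent}
For $0<i\leq n-c$, every element of $\rH^i(X,\cO_X)$ is killed by a power of Frobenius.
\end{lemma}

We first deduce the theorem, and then prove the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
By the two lemmas and \eqref{eqn:range}, $\rH^i(X,\cO_X)=0$ for $0<i<m$. Since also $\rH^0(X,\cO_X)=k$, we get $C_0\in D^{\geq m}$.

For $j>N$ we have $C_j=0$. Let $1\leq j\leq N$. Taking exterior powers in the Euler sequence and in \eqref{eqn:euler} gives exact sequences
\begin{gather*}
0\to\Omega^j_{\PP^N}\to\cO(-j)^{\oplus\binom{N+1}{j}}\to\Omega^{j-1}_{\PP^N}\to0,\\
0\to\Omega^j_X\to E_j\to\Omega^{j-1}_X\to0,
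\end{gather*}
and restriction maps the first to the second. Since $\RG(\PP^N,\cO(-j))=0$, we obtain an exact triangle
\[
C_j\to\RG(X,E_j)\to C_{j-1}\to C_j[1].
\]
The middle term lies in $D^{\geq m-j}$ by \eqref{eqn:Ej}. By induction on $j$, we may assume that $C_{j-1}\in D^{\geq m-j+1}$. Hence $C_j\in D^{\geq m-j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:injective}]
Let $\rho\colon U\to X$ be the punctured affine cone over $X$, which is a $\mathbb G_m$-torsor. The action of $\mathbb G_m$ grades the complex $\rho_*\Omega^\bullet_U$ by weights. Let $\cA^\bullet$ be its part of weight zero.

For the cone over $\PP^N$, the one-forms of weight zero make up the sheaf $\cO(-1)^{\oplus(N+1)}$. Dividing by the conormal bundle gives $\cA^1=E(-1)$, and so $\cA^a=E_a$ for all $a$. Locally on $X$, the sections of $\cA^a$ are the forms $\alpha+\beta\wedge du/u$, where $u$ is a coordinate on the fiber and $\alpha,\beta$ are forms on $X$.

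Since $\rho$ is affine, \eqref{eqn:cartier} gives a bijection $\rho_*\Omega^a_U\to\cH^a(\rho_*\Omega^\bullet_U)$. It multiplies weights by $p$, so it restricts to a bijection between the parts of weight zero. Thus $\cH^a(\cA^\bullet)\cong E_a$ as abelian sheaves. For $a=0$, the inclusion $\cH^0(\cA^\bullet)\to\cA^0$ becomes the $p$-th power map on $\cO_X$. For $i<m$, the hypothesis of Lemma~\ref{lem:cartier} now holds by \eqref{eqn:Ej}, and its conclusion is the assertion.
\end{proof}

For completeness we include a proof of Lemma~\ref{lem:nilpotent}. It uses reduction to the diagonal, as does the proof of Barth's theorem in \cite[\S9]{FL}.

\begin{proof}[Proof of Lemma~\ref{lem:nilpotent}]
Let $Y=X\times X$, let $\Delta\subset Y$ be the diagonal, and let $\cI$ be its ideal. Then $\Delta$ is the zero scheme of the tautological section $\sigma$ of the rank $N$ bundle $V=\cO_X(1)\boxtimes T_{\PP^N}(-1)|_X$.

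\smallskip
\emph{Step 1.} Choose $q=p^e$ so large that $\rH^b(X,\cO_X(-qs))=0$ for all $b<n$ and all $s\geq1$. For $1\leq a\leq N$, we have
\[
F^{e*}\wedge^aV^\vee=\cO_X(-qa)\boxtimes F^{e*}\bigl(\Omega^a_{\PP^N}(a)|_X\bigr).
\]
The Koszul complex on $\PP^N$ gives $\Omega^a_{\PP^N}(a)$ a left resolution of length $N-a$ by direct sums of line bundles $\cO(-s)$ with $s\geq1$. It stays exact after restriction to $X$ and pullback by $F^e$. So the second factor above has no cohomology in degrees less than $n-(N-a)=a-c$. By the K\"unneth formula,
\[
\rH^b(Y,F^{e*}\wedge^aV^\vee)=0\qquad\text{for }b<n-c+a.
\]

Let $Q$ be the Koszul complex of $F^{e*}\sigma$. There is an exact triangle $K\to\cO_Y\to Q\to K[1]$, where $K$ has the term $F^{e*}\wedge^aV^\vee$ in degree $1-a$, for $1\leq a\leq N$. If $i\leq n-c$, then $i+a-1<n-c+a$. Therefore
\begin{equation}\label{eqn:K}
\rH^i(Y,K)=0\qquad\text{for }i\leq n-c.
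\end{equation}

\smallskip
\emph{Step 2.} For a coherent sheaf $\mathcal G$ on $Y$, one has
\[
\varinjlim_l\operatorname{Ext}^b(\cI^l,\mathcal G)=\rH^b(Y\setminus\Delta,\mathcal G)
\]
(this follows from \cite[Exp.~II, Th\'eor\`eme 6]{SGA2}). The complex $Q$ is bounded, and its cohomology sheaves are coherent and supported on $\Delta$. Hence $\varinjlim_l\operatorname{Hom}(\cI^l,Q)=0$, where morphisms are taken in the derived category. So for some $l$, the inclusion $\cI^l\to\cO_Y$ factors through $K$. By \eqref{eqn:K}, the map $\rH^i(Y,\cI^l)\to\rH^i(Y,\cO_Y)$ is zero for $i\leq n-c$.

\smallskip
\emph{Step 3.} Let $\xi\in\rH^i(X,\cO_X)$ with $0<i\leq n-c$. The class $\eta=\mathrm{pr}_1^*\xi-\mathrm{pr}_2^*\xi$ vanishes on $\Delta$, so it comes from $\rH^i(Y,\cI)$. If $p^f\geq l$, then $F^f$ maps $\cI$ into $\cI^l$, and so $F^f\eta=0$ by Step 2. Since $i>0$, the restriction of $F^f\eta$ to a slice $X\times\{x\}$ is $F^f\xi$. Hence $F^f\xi=0$.
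\end{proof}

\subsection{De Rham and crystalline cohomology}

For a smooth proper $k$-scheme $Y$, the complex $\RG_{\cris}(Y/W)$ is a perfect complex of $W$-modules, and there is a functorial isomorphism $\RG_{\cris}(Y/W)\otimes^L_Wk\cong\RG_{\dR}(Y)$ \cite[Theorem 7.24]{BO}. The passage from Hodge cohomology to these theories is formal; compare \cite[\S5]{ABM}.

\begin{theorem}\label{thm:cris}
The restriction maps
\[
\rH^s_{\dR}(\PP^N)\to\rH^s_{\dR}(X)\qquad\text{and}\qquad\rH^s_{\cris}(\PP^N/W)\to\rH^s_{\cris}(X/W)
\]
are bijective for $s<m$ and injective for $s=m$. Moreover, $\rH^s_{\cris}(X/W)$ is torsion-free for $s\leq m$.
\end{theorem}

\begin{proof}
Let $C_{\dR}$ and $C_{\cris}$ be the cones of the two restriction maps of complexes. The Hodge filtration gives $C_{\dR}$ a finite filtration with graded pieces $C_j[-j]$. So $C_{\dR}\in D^{\geq m}$ by Theorem~\ref{thm:hodge}.

Since $C_{\cris}\otimes^L_Wk\cong C_{\dR}$, there are exact sequences
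\[
0\to\rH^s(C_{\cris})/p\to\rH^s(C_{\dR})\to\rH^{s+1}(C_{\cris})[p]\to0.
\]
By Nakayama's lemma, $\rH^s(C_{\cris})=0$ for $s<m$. The case $s=m-1$ also shows that $\rH^m(C_{\cris})$ is torsion-free. It remains to observe that the crystalline cohomology of $\PP^N$ is torsion-free, and that the cokernel of restriction in degree $m$ embeds in $\rH^m(C_{\cris})$.
\end{proof}

\begin{example}
Suppose that $n>2c$, so that $m\geq3$. Then
\[
\rH^2(X,\cO_X)=\rH^0(X,\Omega^2_X)=0,\qquad\rH^1(X,\Omega^1_X)\cong k,\qquad\rH^2_{\cris}(X/W)\cong W,
\]
and $\rH^3_{\cris}(X/W)$ is torsion-free. This applies, for instance, to every smooth fivefold in $\PP^7$, in every characteristic.
\end{example}

\subsection{Hodge cohomology over a general base}

Because there is no restriction on $p$, Theorem~\ref{thm:hodge} holds integrally in families, including families in mixed characteristic.

\begin{corollary}
Let $\Lambda$ be a noetherian ring. Let $\cX\subset\PP^N_\Lambda$ be a closed subscheme which is smooth over $\Lambda$, with geometrically connected fibers of dimension $n=N-c$. Then
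\[
\rH^i(\PP^N_\Lambda,\Omega^j_{\PP^N_\Lambda/\Lambda})\to\rH^i(\cX,\Omega^j_{\cX/\Lambda})
\]
is bijective for $i+j<m$ and injective for $i+j=m$.
\end{corollary}

\begin{proof}
The cone of the restriction map is a perfect complex of $\Lambda$-modules, and its formation commutes with derived base change. Its geometric fibers of positive characteristic lie in $D^{\geq m-j}$ by Theorem~\ref{thm:hodge}. The same is true in characteristic zero. This follows from Barth's theorem, \eqref{eqn:range} and the Hodge decomposition, together with the nonvanishing of the powers of the hyperplane class. A perfect complex whose fibers all lie in $D^{\geq m-j}$ is locally represented by a complex of free modules in degrees $\geq m-j$.
\end{proof}

\section{Flat cohomology and the Brauer group}\label{sec:flat}

We need two results from the literature.
\begin{enumerate}[(1)]
\item (Cotner--Zavyalov \cite[\S3.1]{CZ}.) If $Y'\to Y$ is a Hodge $d$-equivalence of syntomic $k$-schemes, for instance of smooth ones, then the cone of $\RG_{\fppf}(Y,\mu_p)\to\RG_{\fppf}(Y',\mu_p)$ lies in $D^{\geq d}$.
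\item (Barth's theorem in \'etale cohomology; see \cite{AB}, and compare \cite[Theorem 10.5]{Lyubeznik}.) For a prime $\ell\neq p$, the map $\rH^s_{\text{\rm\'et}}(\PP^N,\ZZ/\ell)\to\rH^s_{\text{\rm\'et}}(X,\ZZ/\ell)$ is bijective for $s\leq n-c$ and injective for $s=n-c+1$.
\end{enumerate}

\begin{theorem}\label{thm:flat}
For every finite commutative group scheme $G$ over $k$, the map $\rH^s_{\fppf}(\PP^N,G)\to\rH^s_{\fppf}(X,G)$ is bijective for $s<m$ and injective for $s=m$.
\end{theorem}

\begin{proof}
We follow the d\'evissage of \cite{CZ}. Let $C(G)$ be the cone of the restriction map; we must show that $C(G)\in D^{\geq m}$. A short exact sequence of group schemes gives an exact triangle of cones. So we may assume that $G$ is simple, and hence is one of $\mu_p$, $\alpha_p$, $\ZZ/p$, or $\ZZ/\ell$ with $\ell\neq p$.

For $\mu_p$, apply (1) and Theorem~\ref{thm:hodge}. The groups $\alpha_p$ and $\ZZ/p$ are the kernels of the surjective endomorphisms $x\mapsto x^p$ and $x\mapsto x^p-x$ of $\mathbb G_a$. For them, $C(G)$ is the fiber of an endomorphism of $C_0\in D^{\geq m}$, so it lies in $D^{\geq m}$. For $\ZZ/\ell$ and $m\geq2$, apply (2) and \eqref{eqn:range}. If $m=1$, it is enough to note that $X$ is connected and that $\rH^1(\PP^N,\ZZ/\ell)=0$.
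\end{proof}

\begin{corollary}\label{cor:brauer}
If $n>2c$, then $\Br(X)=0$.
\end{corollary}

\begin{proof}
Since $X$ is smooth, $\Br(X)=\rH^2(X,\mathbb G_m)$ is a torsion group. For any prime $\ell$, including $\ell=p$, the Kummer sequence gives an exact sequence
\[
\Pic(X)/\ell\to\rH^2_{\fppf}(X,\mu_\ell)\to\Br(X)[\ell]\to0.
\]
We have $m\geq3$, so by Theorem~\ref{thm:flat} the middle group is the image of $\rH^2_{\fppf}(\PP^N,\mu_\ell)$. The latter is generated by the class of $\cO(1)$. Hence $\Br(X)[\ell]=0$ for all $\ell$.
\end{proof}

\section{Varieties with small singular locus}\label{sec:singular}

Finally, the results on coherent cohomology extend to singular varieties, with a loss equal to the dimension of the singular locus plus one.

\begin{theorem}
Let $X\subset\PP^N$ be a Cohen--Macaulay closed subvariety of dimension $n$ and codimension $c\geq1$. Let $b$ be the dimension of its singular locus, with $b=-1$ if $X$ is smooth. Then
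\[
\rH^i(X,\cO_X(-w))=0\qquad\text{for all }w\geq0\text{ and }0<ic<n-b-1.
\]
\end{theorem}

\begin{proof}
Fix $i$ as in the statement, and use induction on $b$. For $b=-1$, the case $w>0$ is Corollary~\ref{cor:KAN} and the case $w=0$ is Theorem~\ref{thm:hodge}.

Suppose that $b\geq0$. Then $n\geq3$. By Bertini's theorems, a general hyperplane section $X'\subset\PP^{N-1}$ is a Cohen--Macaulay variety of dimension $n-1$ and codimension $c$, and its singular locus has dimension at most $b-1$. By induction, $\rH^i(X',\cO_{X'}(-w))=0$ for all $w\geq0$. Therefore
\[
\rH^i(X,\cO_X(-w-1))\to\rH^i(X,\cO_X(-w))
\]
is surjective for all $w\geq0$. Since $X$ is Cohen--Macaulay and $i<n$, these groups vanish for large $w$. Hence they vanish for all $w\geq0$.
\end{proof}

\begin{thebibliography}{SGA2}

\bibitem[ABM]{ABM} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma \textbf{9} (2021); arXiv:1909.11437.

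\bibitem[AB]{AB} S.~I. Arkhipov and M.~V. Bondarko, \emph{Some general \'etale weak Lefschetz-type theorems}, arXiv:2507.06816.

\bibitem[Ba]{Barth} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem[BP]{BP} S.~Basu and D.~Patel, \emph{Connectivity of joins, cohomological quantifier elimination, and an algebraic Toda's theorem}, Selecta Math. (N.S.) \textbf{26} (2020).

\bibitem[BO]{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[CZ]{CZ} S.~Cotner and B.~Zavyalov, \emph{Lefschetz theorems in flat cohomology and applications}, arXiv:2204.06121.

\bibitem[De]{Deligne} P.~Deligne, \emph{Cohomologie des intersections compl\`etes}, SGA 7 II, Expos\'e XI, Lecture Notes in Math. 340, Springer, 1973.

\bibitem[DI]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

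\bibitem[Fa]{Faltings} G.~Faltings, \emph{\"Uber lokale Kohomologiegruppen hoher Ordnung}, J. Reine Angew. Math. \textbf{313} (1980), 43--51.

\bibitem[Fe]{Fedorov} T.~Fedorov, \emph{On projective varieties of degree less than their dimension}, arXiv:2612.15357.

\bibitem[Fu]{Fujita} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983, 519--528.

\bibitem[FL]{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[Hara]{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998), 981--996.

\bibitem[Hart]{Hartshorne} R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

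\bibitem[HS]{HS} R.~Hartshorne and R.~Speiser, \emph{Local cohomological dimension in characteristic $p$}, Ann. of Math. (2) \textbf{105} (1977), 45--79.

\bibitem[IY]{IY} R.~Ishizuka and S.~Yoshikawa, \emph{Hodge--Tate splitting and Akizuki--Nakano vanishing in positive characteristic}, arXiv:2609.00567.

\bibitem[Ka]{Katz} N.~M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

\bibitem[Ke]{Keeler} D.~S. Keeler, \emph{Ample filters of invertible sheaves}, J. Algebra \textbf{259} (2003), 243--283.

\bibitem[La]{Larsen} M.~E. Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. \textbf{19} (1973), 251--260.

\bibitem[Ly]{Lyubeznik} G.~Lyubeznik, \emph{\'Etale cohomological dimension and the topology of algebraic varieties}, Ann. of Math. (2) \textbf{137} (1993), 71--128.

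\bibitem[Pe]{Petrov} A.~Petrov, \emph{Decomposition of the de Rham complex for quasi-$F$-split varieties}, preprint, 2025.

\bibitem[Ra]{Raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, C.~P. Ramanujam---a tribute, Springer, 1978, 273--278.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[SZ]{SZ} M.~Schneider and J.~Zintl, \emph{The theorem of Barth--Lefschetz as a consequence of Le Potier's vanishing theorem}, Manuscripta Math. \textbf{80} (1993), 259--263.

\bibitem[Ta]{Tango} H.~Tango, \emph{On the behavior of extensions of vector bundles under the Frobenius map}, Nagoya Math. J. \textbf{48} (1972), 73--89.

\end{thebibliography}

\end{document}
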